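\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathcal T}
\newcommand{\m}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Lloc}{L^1_{\mathrm{loc}}}

\begin{document}

\title[Local universality for repeated differentiation]{Local universality for repeated differentiation of polynomials with complex roots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P_n$ be any sequence of complex polynomials of degree $n$ with bounded roots. Along a subsequence, the roots of the $\lfloor nt\rfloor$-th derivative have a limiting distribution $\mu_t$. We determine how these roots are arranged at the scale $1/n$, and how they move from one derivative to the next, on the absolutely continuous part of $\mu_t$ and on the part carried by curves. No randomness, symmetry, smoothness or rate of convergence is assumed.

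On the absolutely continuous part, almost every root of almost every derivative is isolated and moves by $-1/(nG_t)$, where $G_t$ is the Cauchy transform of $\mu_t$. On curves, the roots crystallize into arithmetic progressions, whose spacing and velocity are given by the two boundary values of $G_t$. The only exception is an explicit resonance, in which the local picture can be a sum of three exponentials. We show that this exception occurs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Previous work}

Let $P_n$ be a polynomial of degree $n$ and let $k\approx nt$ with $0<t<1$. Most of what is known about the roots of $P_n^{(k)}$ concerns their limiting distribution. For real roots, see Steinerberger \cite{Ste19} and Hoskins and Kabluchko \cite{HK23}. For radial distributions, the limit was found by Feng and Yao \cite{FY19} for independent coefficients, and by O'Rourke \cite{OR26} and Jalowy \cite{Jal26} for independent roots. Deterministic polynomials $p(z^m)$ were treated by Galligo, Najnudel, and Vu \cite{GNV25}, Najnudel and Vu \cite{NV26}, and Hall and Perales \cite{HP26}.

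The formulas in these papers were predicted from a picture of what one differentiation does to one root. The picture has two forms. The first is meant for roots that fill a region of the plane.

\medskip
\textbf{Pairing principle.} \emph{A root $w$ of $P_n^{(k)}$ gives way to a root of $P_n^{(k+1)}$ at about $w-1/(nG_t(w))$, where $G_t$ is the Cauchy transform of the limiting root distribution.}
\medskip

This is Idea 1.2 of Hall, Ho, Jalowy, and Kabluchko \cite{HHJK}, and it underlies the root motion proposed there and in \cite{HP26}. It has been proved for the first derivative of several classes of random polynomials \cite{Han17,KS19,OW20}. It cannot hold for every polynomial and every $k$: if $P_n^{(k)}$ is a square, half of its roots do not move. The second form is meant for real roots.

\medskip
\textbf{Crystallization principle.} \emph{Repeated differentiation makes real roots locally equally spaced.}
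\medskip

Farmer and Rhoades \cite{FR05} proved this for a class of real entire functions of order one. Further results for real roots are in \cite{PS17,KT22,COR24}.

Complex roots also gather on curves. This happens for powers of a fixed polynomial \cite{BHS24}, for the polynomials $p(z^m)$ with $m$ fixed \cite{HP26}, and for $z^{2m}-z^m$. Curves are where the usual description breaks down. The Cauchy transform jumps across them, so the pairing principle has no meaning there. As Hall and Perales note, the initial distribution may then fail even to determine the later ones. We know of no general result on the arrangement of the roots along such curves, nor of a proof of either principle for arbitrary complex polynomials.

\subsection{Our results}

We prove both principles for arbitrary sequences of polynomials. Specifically:
\begin{itemize}
\item The pairing principle holds for almost all roots of almost all derivatives on the absolutely continuous part of the limit.
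\item On any curve in the limit, the roots are locally equally spaced and move with an explicit velocity, unless an explicit resonance condition holds.
\item In the resonant case the local picture is a sum of at most three exponentials, and three can be needed.
\end{itemize}

Let $P_n$ be monic of degree $n$, where $n$ runs through an infinite set and all roots lie in a fixed disk. Let $\mu_{n,k}$ put mass $1/n$ at each root of $P_n^{(k)}$. We call $(\mu_t)$ the \emph{limiting flow} if $\mu_{n,k_n}\to\mu_t$ weakly whenever $k_n/n\to t\in\T$, where $\T\subset(0,1)$ has countable complement. Every sequence has a subsequence with a limiting flow (Lemma \ref{flow.lem}).

Write $U_t$ for the logarithmic potential of $\mu_t$, and $D(z,r)$ for a closed disk. Let $\mu_t^{\rm ac}$ be the absolutely continuous part of $\mu_t$. Let $\mu_t^{\rm curve}$ be the part that has a density with respect to arclength on countably many rectifiable curves.

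Suppose $U_t(z)>-\infty$. We call $z$ a \emph{smooth point} of $\mu_t$ if there are $\xi\ne0$ and $K$ such that
\begin{equation}\label{smooth}
U_t(z+x)\le U_t(z)+\re(\xi x)+K|x|^2,\qquad x\in\C.
\end{equation}
We then write $G_t(z)=\xi$; this is the Cauchy transform at almost every such point. We call $z$ a \emph{jump point} if there are numbers $G^+\ne G^-$ such that
\begin{equation}\label{jump}
\frac{U_t(z+rx)-U_t(z)}{r}\longrightarrow\max\{\re(G^+x),\re(G^-x)\}\quad\text{in }\Lloc\text{ as }r\to0.
\end{equation}
These are the values of the Cauchy transform on the two sides of the curve. Neither definition is an assumption: $\mu_t^{\rm ac}$ is always carried by smooth points and $\mu_t^{\rm curve}$ by jump points (Lemma \ref{points.lem}).

We next list the local models. For distinct nonzero $\xi_1,\xi_2$, put
\[
Z(\xi_1,\xi_2)=\bigl\{\xi=(1-s)\xi_1+s\xi_2:\ 0\le s\le1,\ |\xi|=|\xi_1|^{1-s}|\xi_2|^s\bigr\}.
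\]
This set consists of $\xi_1$, $\xi_2$, and at most one more point. If there is a third point, we call the pair \emph{resonant}. There is none when $|\xi_1|=|\xi_2|$ or $\xi_1/\xi_2>0$. Define
\[
\F(\xi)=\{xe^{\xi x}\},\qquad
\F(\xi_1,\xi_2)=\Bigl\{\sum_{\xi\in Z(\xi_1,\xi_2)}c_\xi e^{\xi x}:\ \sum c_\xi=0,\ \max|c_\xi|=1\Bigr\}.
\]
Let $\F_{t,z}=\F(G_t(z))$ at a smooth point, and $\F_{t,z}=\F(G^+,G^-)$ at a jump point with $G^\pm\neq0$.

A zero $x_0$ of an entire function $f$ is \emph{$\eps$-close} to a family $\F$ if, for some $A\in\C$ and $F\in\F$,
\[
|Af(x_0+x)-F(x)|\le\eps,\qquad |x|\le1/\eps.
\]
For a root $w$ of $P_n^{(k)}$ we use the same definition with $P_n^{(k)}(w+x/n)$ in place of $f(x_0+x)$.

\begin{theorem}\label{main.thm}
Suppose $P_n$ has limiting flow $(\mu_t)$. For almost every $t$, the family $\F_{t,z}$ is defined for $(\mu_t^{\rm ac}+\mu_t^{\rm curve})$-almost every $z$. Let $E\subset\T\times\C$ be a Borel set on which it is defined, with slices $E_t$, and let $\eps>0$. Count the pairs $(k,w)$ such that $w$ is a root of $P_n^{(k)}$ that is $\eps$-close to $\F_{t,z}$ for some $(t,z)\in E$ within distance $\eps$ of $(k/n,w)$. Their number is at least
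\[
n^2\int_0^1(\mu_t^{\rm ac}+\mu_t^{\rm curve})(E_t)\,dt-o(n^2).
\]
\end{theorem}

The derivatives of $P_n$ have about $n^2/2$ roots altogether. Thus if $\mu_t=\mu_t^{\rm ac}+\mu_t^{\rm curve}$ for almost every $t$, the theorem describes all but $o(n^2)$ of them.

Differentiating the models gives the motion of the roots. Near a typical root $w$ at a smooth point, the only root of $P_n^{(k+l)}$ at scale $1/n$ is at $w-l/(nG_t(z))+o(1/n)$, for each fixed $l\ge0$. At a nonresonant jump point the model is $e^{G^+x}-e^{G^-x}$, so the nearby roots of $P_n^{(k+l)}$ are
\begin{equation}\label{lattice}
w+\frac1n\cdot\frac{2\pi ij-l\log(G^+/G^-)}{G^+-G^-}+o(1/n),\qquad j\in\mathbb Z.
\end{equation}
If we follow the nearest root, and $G^+/G^-$ is not negative, the two cases give a single law for the velocity:
\begin{equation}\label{velocity}
v=-\int_0^1\frac{ds}{(1-s)G^-+sG^+},
\end{equation}
with $G^+=G^-=G_t(z)$ at a smooth point.

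On curves no averaging over $k$ is needed, and we can also say how the curves move.

\begin{theorem}\label{curves.thm}
For almost every $t$ and $\mu_t$-almost every jump point $z$, we have $G^\pm\ne0$, and for every $\eps>0$ and every sequence $k_n/n\to t$,
\[
\lim_{r\to0}\limsup_{n\to\infty}\frac1{nr}\,\#\bigl\{\text{roots of }P_n^{(k_n)}\text{ in }D(z,r)\text{ not $\eps$-close to }\F_{t,z}\bigr\}=0.
\]
Up to a null set for $dt\otimes\mu_t$, the jump points $(t,z)$ lie on countably many Lipschitz surfaces, whose tangent vectors $(s,y)$ satisfy
\begin{equation}\label{RH}
\re\bigl((G^+-G^-)y\bigr)+s\log|G^+/G^-|=0.
\end{equation}
\end{theorem}

For comparison, $D(z,r)$ contains about $nr|G^+-G^-|/\pi$ roots.

\begin{remark}[What is not proved]
We say nothing about atoms of $\mu_t$, or about a singular part that is not carried by curves. We do not know whether a non-atomic part of that kind can be present for a set of times of positive measure. We obtain no rates, and we follow roots through a bounded number of steps only. The mesoscopic line formation for independent roots, posed as a problem in \cite{Jal26}, takes place at a coarser scale and is not addressed.
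\end{remark}

Our main tools are two results about entire functions. The first treats functions that grow like a single exponential.

\begin{theorem}\label{one.thm}
For all $\eps,\delta>0$ there is $\eta>0$ with the following property. Let $1\le N\le\eta R$ and $R\le\eta T$, with $T$ an integer. Let $f$ be entire, and suppose that the functions $q_k=e^{-x}f^{(k)}$ are not identically zero and satisfy
\begin{equation}\label{doubling}
\max_{D(-k,32R)}|q_k|\le e^N\max_{D(-k,R)}|q_k|,\qquad 0\le k\le T.
\end{equation}
Then, with at most $\delta NT$ exceptions in total, the zeros of $f^{(k)}$ in $D(-k,R)$, $0\le k\le T$, are $\eps$-close to $\F(1)$.
\end{theorem}

The second treats functions that grow like the larger of two exponentials.

\begin{theorem}\label{two.thm}
Let $\xi_1,\xi_2$ be distinct and nonzero, and put
\[
W_\sigma(x)=\max_{i=1,2}\bigl(\re(\xi_ix)+\sigma\log|\xi_i|\bigr).
\]
Let $R\to\infty$ along a sequence. For each $R$, let $f_{-1},f_0,f_1$ be entire functions with $f_0=f_{-1}^{(l_-)}$ and $f_1=f_0^{(l_+)}$, where $l_\pm/R\to1$. Suppose that for $\sigma=-1,0,1$ the functions $R^{-1}\log|f_\sigma(Rx)|$ are at most $C(1+|x|)$ and converge to $W_\sigma$ in $\Lloc$. Then for every $\eps>0$, all but $o(R)$ of the zeros of $f_0$ in $D(0,R)$ are $\eps$-close to $\F(\xi_1,\xi_2)$.
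\end{theorem}

Theorem \ref{one.thm} rests on a sum rule in which every nearby cluster of roots is charged a positive amount and an isolated root is charged nothing. The sum rule is a relative of Voorhoeve's complex Rolle theorem \cite{Voo76} and of Kruzhkov's entropy inequalities for conservation laws. Our treatment of the jump points also follows the pattern of that subject; compare \cite{DOW03}. That two competing exponentials produce a line of zeros is classical \cite{BKW78}. The work in Theorem \ref{two.thm} is to derive such a representation from growth rates alone.

\section{Functions with one frequency}

In this section we prove Theorem \ref{one.thm}. It is enough to take a sequence of data with $N/R\to0$ and $R/T\to0$, and to show that the number of exceptions is $o(NT)$.

Put $h_k=q_k'/q_k$. Since $q_{k+1}=q_k+q_k'=(1+h_k)q_k$, we have
\begin{equation}\label{rec}
h_{k+1}=h_k+\frac{h_k'}{1+h_k}.
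\end{equation}
By \eqref{doubling}, Jensen's formula and the Borel--Carath\'eodory inequality, $q_k$ has $O(N)$ zeros $a$ in $D(-k,16R)$. Moreover, on $D(-k,8R)$,
\begin{equation}\label{partial}
h_k(x)=\sum_a\frac{m_a}{x-a}+e_k(x),\qquad |e_k^{(j)}|\le CN/R^{j+1}\quad(j=0,1,2).
\end{equation}
Here $\sum_a$ runs over distinct zeros, $m_a$ is the multiplicity, and $\sum_am_a=O(N)$. In particular,
\begin{equation}\label{Lp}
\int_{D(-k,8R)}|h_k|^p\,dA\le CN^pR^{2-p},\qquad p=1,\ 3/2.
\end{equation}
A \emph{cutoff} is a smooth function $0\le\chi\le1$, supported in $D(0,6R)$, whose first and second derivatives are $O(R^{-1})$ and $O(R^{-2})$. We write $\chi_k(x)=\chi(x+k)$.

\subsection{A sum rule}

\begin{lemma}\label{count.lem}
If $\phi$ is a fixed bounded function of compact support, then
\[
\int\chi_k\,\phi(h_k)\,|h_k'|^2\,dA=\Bigl(\int\phi\,dA\Bigr)\sum_a\chi_k(a)+O(N/R).
\]
\end{lemma}

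\begin{proof}
The function $\Xi(\zeta)=\frac1{2\pi}\int\log|1-\zeta/\zeta'|\,\phi(\zeta')\,dA(\zeta')$ satisfies $\Delta\Xi=\phi$ and $|\Xi(\zeta)|\le C|\zeta|$. Since $h_k$ has simple poles,
\[
\Delta[\Xi(h_k)]=\phi(h_k)|h_k'|^2-\Bigl(\int\phi\,dA\Bigr)\sum_a\delta_a.
\]
Test against $\chi_k$ and use \eqref{Lp}.
\end{proof}

For real $\tau\ne0$, put $Q(\zeta)=2\tau\im\zeta-|\zeta|^2$ and $\Psi=\max(Q,0)$. The set
\begin{equation}\label{horo}
\Omega_\tau=\{Q>0\}=\{\zeta:-2\tau\im(1/\zeta)>1\}
\end{equation}
is a disk tangent to the real axis at $0$. Define
\[
\E_\tau(\zeta,\tilde\zeta)=\Psi(\tilde\zeta)-1_{\Omega_\tau}(\zeta)\,Q(\tilde\zeta).
\]
This equals $|Q(\tilde\zeta)|$ if exactly one of $\zeta,\tilde\zeta$ lies in $\Omega_\tau$, and it is zero otherwise.

\begin{lemma}\label{sum.lem}
For each fixed $\tau\neq0$,
\[
\sum_{k<T}\int_{D(-k,4R)}\E_\tau(h_k,h_{k+1})\,dA+\sum_{k<T}\ \sum_{a\in D(-k,4R)}(m_a-1)=o(NT).
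\]
\end{lemma}

\begin{proof}
Write $h=h_k$ and $\Omega=\Omega_\tau$, and note that $-1\notin\overline\Omega$. Since $Q$ is quadratic, \eqref{rec} gives
\[
\Psi(h_{k+1})-\Psi(h)=\E_\tau(h,h_{k+1})+1_\Omega(h)\Bigl(2\re\frac{\partial Q(h)\,h'}{1+h}-\frac{|h'|^2}{|1+h|^2}\Bigr),
\]
where $\partial$ is the Wirtinger derivative. Put $\omega(\zeta)=-1_\Omega(\zeta)\,\partial Q(\zeta)\,\zeta/(1+\zeta)$, and let $\partial_1$ denote the derivative in $\re x$. The identity becomes
\begin{equation}\label{entropy}
\Psi(h_{k+1})-\Psi(h)-\partial_1[\Psi(h)]=\E_\tau(h,h_{k+1})+2\re\bigl(\omega(h)h'\bigr)-\frac{1_\Omega(h)|h'|^2}{|1+h|^2}.
\end{equation}
Choose a cutoff equal to $1$ on $D(0,4R)$. We multiply \eqref{entropy} by $\chi_k$, integrate, and sum over $k<T$.

On the left we sum and integrate by parts. We have $\Psi(h)\le C|h|$ and $\chi_{k-1}-\chi_k+\partial_1\chi_k=O(R^{-2})$. By \eqref{Lp}, the total is $O(NR+TN/R)$.

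By Lemma \ref{count.lem}, the last term of \eqref{entropy} contributes $-\kappa\sum_a\chi_k(a)+O(N/R)$ for each $k$, where $\kappa=\int_\Omega|1+\zeta|^{-2}dA>0$.

For the middle term on the right, let
\[
\Theta(\zeta)=\frac1\pi\int\frac{\omega(\zeta')}{\overline{\zeta-\zeta'}}\,dA(\zeta').
\]
This function is bounded, is smooth at infinity, and satisfies $\partial\Theta=\omega$. Hence $\omega(h)h'=\partial[\Theta(h)]$. We have $|\omega(\zeta')|\le C|\zeta'|$ and
\[
\frac1{\zeta-\zeta'}=-\frac1{\zeta'}-\frac{\zeta}{\zeta'^2}+\frac{\zeta^2}{\zeta'^2(\zeta-\zeta')}.
\]
It follows that $\Theta(\zeta)=\Theta(0)+\gamma\bar\zeta+O(|\zeta|^{3/2})$ on $\C$, for a constant $\gamma=\gamma(\tau)$. Since $\partial\bar h=\pi\sum_am_a\delta_a$, the middle term contributes
\[
2\pi\re\gamma\sum_am_a\chi_k(a)+O\bigl(N(N/R)^{1/2}\bigr),
\]
by \eqref{Lp}. Altogether,
\begin{equation}\label{rule}
\sum_{k<T}\Bigl(\int\chi_k\,\E_\tau(h_k,h_{k+1})\,dA+\sum_a(2\pi m_a\re\gamma-\kappa)\chi_k(a)\Bigr)=o(NT).
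\end{equation}

To identify $\re\gamma$, apply \eqref{rule} to $q_k=x+k$, with $N=\log32$. Here $1/h_{k+1}=1/h_k+1$, so $\E_\tau$ vanishes by \eqref{horo}. Therefore $2\pi\re\gamma=\kappa$. All terms in \eqref{rule} are now nonnegative, and the lemma follows.
\end{proof}

\subsection{Local limits}

\begin{proof}[Proof of Theorem \ref{one.thm}]
Take a new cutoff, equal to $1$ on $D(0,R)$ and supported in $D(0,2R)$. Let $\Omega'=D(i,1/2)\subset\Omega_1$. On pairs $(k,x)$ with $1\le k<T$, consider the measure
\[
d\lambda=\chi_k\,1_{\Omega'}(h_k)\,|h_k'|^2\,dA.
\]
By Lemmas \ref{count.lem} and \ref{sum.lem}, its total mass is
\begin{equation}\label{mass}
\frac\pi4\sum_k\sum_am_a\chi_k(a)+o(NT).
\end{equation}
Fix a large number $A$. We discard four sets.

\begin{enumerate}
\item The set where $|h_k'|>A$. If also $h_k\in\Omega'$, then \eqref{rec} gives $\E_1(h_k,h_{k+1})\ge|h_k'|^2/20$. So this set has mass $o(NT)$. On what remains, $\lambda$ has density at most $A^2$.
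\item The set where $|h_k'|<1/A$. By \eqref{partial} and the weak $(1,1)$ bound for the Beurling transform, the part of $D(-k,2R)$ where $|h_k'|>s$ has area at most $CN/s$. So this set has mass at most $CNT/A$.
\item The set where $\sum_am_a|x-a|^{-3}>A^9$. Removing the disks $D(a,A^{-3})$ and applying Markov's inequality, we see that it has area at most $CNA^{-6}$ for each $k$. Its remaining mass is at most $CNTA^{-4}$.
\item For fixed $\tau$ and $\rho$, the integral of $\int_{D(x,\rho)}\E_\tau(h_{k-1},h_k)\,dA$ over what remains is $o(NT)$, by Fubini's theorem and Lemma \ref{sum.lem}. By a diagonal argument we can discard mass $o(NT)$ so that this quantity tends to zero uniformly, for each rational $\tau\ne0$ and each integer $\rho$.
\end{enumerate}

Take any sequence of pairs $(k,x_*)$ that survive, with $h_k(x_*)\in\Omega'$ and $\chi_k(x_*)>0$. We claim that along a subsequence
\begin{equation}\label{linear}
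q_k(x_*+x)/q_k(x_*)\longrightarrow1+\zeta x
\end{equation}
locally uniformly, for some $\zeta\in\Omega'$.

Factor the left side using \eqref{partial} and the Weierstrass factors of genus two. By (1) and (3), it is at most $\exp(C_A(1+|x|^3))$ in modulus for $|x|\le R$. So a subsequence converges to an entire function $q$ of finite order. Put $h=q'/q$. Then $h(0)\in\Omega'$, and $h$ is not constant, by (2).

Next we go back one step. The function $p(x)=q_{k-1}(x_*+x)/q_k(x_*)$ solves the linear equation $p+p'=q_k(x_*+x)/q_k(x_*)$. If $p(0)\to\infty$, then $p/p(0)\to e^{-x}$ and $h_{k-1}(x_*+x)\to-1$. In that case $\E_1(h_{k-1},h_k)$ tends to $\Psi(h)$, which is positive near $0$, contradicting (4).

So along a subsequence $p$ tends to an entire function $p_\infty$ with $p_\infty+p_\infty'=q$. Its logarithmic derivative $h_-$ is not constant, because $h$ is not. By (4) and Fatou's lemma, $\E_\tau(h_-,h)=0$ almost everywhere, for every rational $\tau\neq 0$. By \eqref{horo}, this forces $\im(1/h_-)=\im(1/h)$. Hence $1/h-1/h_-$ is a constant $c$.

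The pair $h_-,h$ satisfies \eqref{rec}, so $c\ne0$. Substituting $u=1/h$ in \eqref{rec} gives
\[
uu'=c(u+1-c),\qquad\text{equivalently}\qquad h'=-ch^2\bigl(1+(1-c)h\bigr).
\]
If $q$ had no zeros, $h$ would be a nonconstant polynomial, which the second equation rules out. So $u$ vanishes somewhere, and the first equation gives $c=1$. Then $u'=1$ and $q$ is linear, which proves \eqref{linear}.

We may assume that $\eps$ is small. By \eqref{linear}, far along the sequence every surviving pair $(k,x_*)$ is within distance $3$ of a zero $a$ of $f^{(k)}$ that is $\eps$-close to $\F(1)$. By Rouch\'e's theorem, $h_k$ takes each value in $\Omega'$ at most once in $D(a,3)$. So this disk has $\lambda$-mass at most $\frac\pi4\chi_k(a)+O(1/R)$. Comparing with \eqref{mass}, we find that the other zeros have total weight at most $CNT/A+o(NT)$. Since $A$ is arbitrary, the proof is complete.
\end{proof}

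\section{Functions with two frequencies}

In this section we prove Theorem \ref{two.thm}. We may pass to subsequences freely. We use two standard facts \cite[Theorem 4.1.9]{Hor}. A sequence of subharmonic functions that is locally bounded above has a subsequence that converges in $\Lloc$ or tends to $-\infty$ locally uniformly. If subharmonic functions $v_j$ converge in $\Lloc$ to a subharmonic function $v$, then $\limsup\max_D(v_j-\phi)\le\max_D(v-\phi)$ for every closed disk $D$ and continuous $\phi$. When $v$ is continuous, these maxima converge.

\subsection{Estimates for a fixed order}

For an entire function $F$, write $\|F\|_{\zeta,\rho}=\max_{|x|\le\rho}|F(x)e^{-\zeta x}|$.

\begin{lemma}\label{cauchy.lem}
For all $\zeta\in\C$, $\rho>0$ and $l\ge0$,
\begin{equation}\label{forward}
|F^{(l)}(0)|\le(|\zeta|+l/\rho)^l\,\|F\|_{\zeta,\rho}.
\end{equation}
If $m\ge l\ge1$, then
\begin{equation}\label{taylor}
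|F(0)|\le\int_0^{5m}|F^{(l)}(-s)|\frac{s^{l-1}}{(l-1)!}\,ds+e^{-m}\|F\|_{1,6m}.
\end{equation}
Consequently, for $\zeta\ne0$, $m\ge l\ge0$ and $\rho=6m/|\zeta|$,
\begin{equation}\label{backward}
|F(0)|\le|\zeta|^{-l}\|F^{(l)}\|_{\zeta,\rho}+e^{-m}\|F\|_{\zeta,\rho}.
\end{equation}
\end{lemma}

\begin{proof}
For \eqref{forward}, write $F=e^{\zeta x}q$ and use the Leibniz rule with $|q^{(j)}(0)|\le(l/\rho)^j\|F\|_{\zeta,\rho}$ for $j\le l$.

For \eqref{taylor}, use Taylor's formula at $-5m$ with integral remainder. For $j<l$, \eqref{forward} gives $|F^{(j)}(-5m)|\le2^je^{-5m}\|F\|_{1,6m}$. Also
\[
e^{-5m}\sum_{j<l}\frac{(10m)^j}{j!}\le(10e^{-4})^m\le e^{-m}.
\]
Finally, \eqref{taylor} implies \eqref{backward} for $\zeta=1$, and the general case follows by scaling.
\end{proof}

\subsection{Splitting into at most three terms}

After a rotation, $\xi_i=\zeta(\beta_i)$, where $\zeta(\beta)=\alpha-i\beta$ with $\alpha,\beta$ real and $\beta_1<\beta_2$. Thus $\re(\zeta(\beta)x)=\alpha\re x+\beta\im x$. Let $\ell(\beta)$ be the affine function that agrees with $\log|\zeta(\beta)|$ at $\beta_1$ and $\beta_2$, and let $\ell'$ be its slope. Then $Z(\xi_1,\xi_2)=\zeta(B)$, where
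\[
B=\{\beta\in[\beta_1,\beta_2]:\log|\zeta(\beta)|=\ell(\beta)\}.
\]
The equation $\beta/(\alpha^2+\beta^2)=\ell'$ has at most two solutions, and at most one if $\alpha=0$. By Rolle's theorem, $B$ has at most three points.

Write $f=f_0$, $\mathbb B=D(0,4R)$ and $M=1+\max|\xi_i|$. For any function $g$, put
\[
g^*(x)=\max_{y\in\mathbb B}|g(y)|e^{-M|x-y|}.
\]
The convergence to $W_0$ gives
\begin{equation}\label{star}
R^{-1}\log f^*(Rx)\ge W_0(x)-o(1)\quad\text{uniformly for }|x|\le4.
\end{equation}

\begin{lemma}\label{split.lem}
Along a subsequence, there are a set $B'$ with $\{\beta_1,\beta_2\}\subset B'\subset B$ and entire functions $q_\beta$ such that $R^{-1}\log|q_\beta(Rx)|\to0$ in $\Lloc$ and
\begin{equation}\label{split}
f=\sum_{\beta\in B'}e^{\zeta(\beta)x}q_\beta+o(f^*)\quad\text{uniformly on }\mathbb B.
\end{equation}
\end{lemma}

\begin{proof}
We use the Gaussian frequency filters familiar from the FBI transform. For a large constant $L$ and $\beta\in\R$, set
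\[
\Pi_\beta F(x)=\frac1{2\pi}\int_\R F(x-u)\exp\Bigl(\zeta(\beta)u-\frac{u^2}{2LR}\Bigr)du.
\]
These operators commute with differentiation, and $\int_\R\Pi_\beta f\,d\beta=f$ by Fourier inversion. Moving the contour to $\im u=Rv$ gives
\begin{equation}\label{filter}
R^{-1}\log|\Pi_\beta f_\sigma(Rx)|\le W_\sigma(x-iv)+\beta v+\frac{v^2}{2L}+o(1),
\end{equation}
uniformly in $\beta\in\R$ and locally uniformly in $(x,v)$. The bound $C(1+|x|)$ takes care of the tails of the integral. With $v=\im x+\sigma\ell'$, this reads
\begin{equation}\label{filter2}
R^{-1}\log|\Pi_\beta f_\sigma(Rx)|\le\re(\zeta(\beta)x)+\sigma\ell(\beta)+\frac{(\im x+\sigma\ell')^2}{2L}+o(1).
\end{equation}

Fix a small $\eta>0$ and let $|x|\le\eta^{-1/2}$. We estimate $\Pi_\beta f(Rx)$ for $\beta$ at distance at least $\eta$ from $B$. On the part of this set in $[\beta_1,\beta_2]$, we have $|\log|\zeta(\beta)|-\ell(\beta)|\ge\gamma$ for some $\gamma=\gamma(\eta)\in(0,1)$. There are three cases.

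\emph{The case $\beta\in[\beta_1,\beta_2]$ and $\log|\zeta(\beta)|\le\ell(\beta)-\gamma$.} Choose $\rho$ so large that $\log(|\zeta(\beta)|+1/\rho)\le\ell(\beta)-\gamma/2$ for all such $\beta$. Apply \eqref{forward} to $\Pi_\beta f_{-1}$ at the point $Rx$, with radius $\rho R$. By \eqref{filter2},
\begin{equation}\label{gain}
R^{-1}\log|\Pi_\beta f(Rx)|\le\re(\zeta(\beta)x)-\gamma/2+C_\eta/L+o(1).
\end{equation}

\emph{The case $\beta\in[\beta_1,\beta_2]$ and $\log|\zeta(\beta)|\ge\ell(\beta)+\gamma$.} Now $|\zeta(\beta)|\ge\min|\xi_i|$. Apply \eqref{backward} to $\Pi_\beta f$ at $Rx$, with $l=l_+$ and $m=2R$. Using \eqref{filter2} for $\sigma=1$ and $\sigma=0$, we obtain \eqref{gain} again. In both cases, $\re(\zeta(\beta)x)\le W_0(x)$.

\emph{The case $\beta\notin[\beta_1,\beta_2]$.} Taking $v=\pm1$ in \eqref{filter} gives the bound
\[
W_0(x)-\operatorname{dist}(\beta,[\beta_1,\beta_2])+\frac1{2L}+o(1).
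\]

For $\beta\in B$, let $A_\beta=\int_{\beta-\eta}^{\beta+\eta}\Pi_{\beta'}f\,d\beta'$. Take $L$ large in terms of $\eta$. The three cases and \eqref{star} show that $|f-\sum_BA_\beta|\le\eta f^*$ on $\mathbb B$ for large $R$. Also, by \eqref{filter2},
\[
R^{-1}\log|A_\beta(Rx)|\le\re(\zeta(\beta)x)+2\sqrt\eta,\qquad|x|\le\eta^{-1/2}.
\]

Now let $\eta\to0$ slowly with $R$, and put $q_\beta=e^{-\zeta(\beta)x}A_\beta$. Along a subsequence, $R^{-1}\log|q_\beta(Rx)|$ tends to $-\infty$ or to a nonpositive subharmonic function on $\C$, which must be constant. If the limit is negative, then $A_\beta=o(f^*)$ on $\mathbb B$ by \eqref{star}, and we omit $\beta$. This proves \eqref{split}.

It follows that $f^*\le2\sum_{B'}A_\beta^*$. Comparing with \eqref{star} at $x=\pm i$ shows that $\beta_1,\beta_2\in B'$.
\end{proof}

\subsection{Counting the zeros}

The functions $q_\beta$ may be very irregular. We must show that this does not happen where the zeros of $f$ are. We use the following consequence of Calder\'on's theorem; see \cite{MM94} or \cite[Chapters 2 and 3]{Tol14}. Let $\Gamma$ be a Lipschitz graph with constant at most $1$, and let $\nu$ be a finite positive measure on $\C$. Then
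\begin{equation}\label{maximal}
\sup_{\rho>0}\Bigl|\int_{|a-x|>\rho}\frac{d\nu(a)}{x-a}\Bigr|+\sup_{\rho>0}\frac{\nu(D(x,\rho))}{\rho}\le\delta
\end{equation}
for all $x\in\Gamma$ outside a set of length at most $C\nu(\C)/\delta$, where $C$ is absolute.

\begin{proof}[Proof of Theorem \ref{two.thm}]
\emph{Step 1: Lipschitz majorants.} For $\beta\in B'$, let $\nu_\beta$ count the zeros of $q_\beta$ in $D(0,8R)$. By Lemma \ref{split.lem} there is $\delta\to0$ such that $\nu_\beta(\C)\le\delta^2R$, and such that the harmonic function $\log|q_\beta(x)|-\int\log|x-a|\,d\nu_\beta(a)$ has gradient at most $\delta$ on $\mathbb B$. With an absolute constant $C_0$ to be fixed, put
\[
w_\beta(x)=\max_{y\in\mathbb B}\bigl(\log|q_\beta(y)|-C_0\delta|x-y|\bigr),
\]
\[
u_\beta(x)=\re(\zeta(\beta)x)+w_\beta(x),\qquad u=\max_{\beta\in B'}u_\beta.
\]
Then $w_\beta$ is $C_0\delta$-Lipschitz and is $o(R)$ on $\mathbb B$, and $u$ is $M$-Lipschitz. By \eqref{split}, $f^*\le4e^u$ on $\mathbb B$.

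Call $x\in D(0,3R)$ \emph{good} if $w_\beta(x)=\log|q_\beta(x)|$ for every $\beta\in B'$. At a good point, $|q_\beta(x+y)/q_\beta(x)|\le e^{C_0\delta|y|}$ for $|y|\le R$. So this ratio tends to $1$ locally uniformly in $y$. Therefore
\begin{equation}\label{goodlimit}
e^{-u(x)}f(x+y)=\sum_{\beta\in B'}c_\beta e^{\zeta(\beta)y}+o(1),\qquad|c_\beta|=e^{u_\beta(x)-u(x)},
\end{equation}
locally uniformly in $y$ and uniformly over good points. It follows that, for fixed $H$ and large $R$, every zero of $f$ within distance $H$ of a good point is $\eps$-close to $\F(\xi_1,\xi_2)$.

\emph{Step 2: Most crossing points are good.} For $\beta>\beta'$, we have $u_\beta-u_{\beta'}=(\beta-\beta')\im x+w_\beta-w_{\beta'}$. So over $[-R,R]$ the set $\{u_\beta=u_{\beta'}\}\cap\mathbb B$ is a graph of height $o(R)$ and Lipschitz constant $o(1)$.

Suppose \eqref{maximal} holds at $x$ for $\nu=\nu_\beta$. Let $y\in\mathbb B$ and $\rho=|y-x|$. We use $\log|1+s|\le\re s+|s|^2/2$ for the distant zeros, and obtain
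\begin{align*}
\log\Bigl|\frac{q_\beta(y)}{q_\beta(x)}\Bigr|\le2\delta\rho&+\int_{|a-x|\le2\rho}\log\Bigl(1+\frac\rho{|a-x|}\Bigr)d\nu_\beta(a)\\
&+\int_{|a-x|>2\rho}\frac{\rho^2}{|a-x|^2}\,d\nu_\beta(a).
\end{align*}
By the density bound in \eqref{maximal}, the right side is at most $C_0\delta\rho$ for an absolute constant $C_0$. With this choice, $w_\beta(x)=\log|q_\beta(x)|$. Hence, for all $s\in[-R,R]$ outside a set of measure $O(\delta R)$, the points above $s$ on all the graphs are good. Call such $s$ good.

\emph{Step 3: There are enough zeros near good points.} Put $\theta=(\beta_2-\beta_1)/2\pi$ and fix $L$. We claim that there is $H$ with the following property for large $R$. If an interval $I\subset[-R,R]$ of length $L$ contains a good $s$, then $f$ has at least $\theta L-6$ zeros with real part in $I$ and within distance $H$ of a good point on one of the graphs.

We need a classical fact. A sum $\sum c_\beta e^{-i\beta y}$ of at most three nonzero terms, with extreme exponents $\beta'<\beta''$, has at least $(\beta''-\beta')L/2\pi-3$ zeros in any open vertical strip of width $L$. This follows from the argument principle: on a vertical line the argument changes by at most $3\pi$, since a real exponential sum with three terms has at most two real zeros.

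As we go up the line $\re x=s$, the index $\beta$ for which $u=u_\beta$ increases. Let $x_-$ be the last point where $u=u_{\beta_1}$, and let $x_+$ be the first point where $u=u_{\beta_2}$. Both lie on the graphs, so both are good. If the claim fails, it fails along a subsequence with $H\to\infty$, and we take limits in \eqref{goodlimit} at $x_\pm$.

If $|x_+-x_-|$ stays bounded, the limit at $x_+$ contains both $\beta_1$ and $\beta_2$. If $|x_+-x_-|\to\infty$, there is a third index $\beta_0$, and $u=u_{\beta_0}$ between $x_-$ and $x_+$. The limit at $x_-$ then contains $\beta_1,\beta_0$, and the limit at $x_+$ contains $\beta_0,\beta_2$. In either case Hurwitz's theorem gives at least $\theta L-6$ zeros at bounded distance from $x_\pm$. This contradiction proves the claim.

Divide $[-R,R]$ into intervals of length $L$. All but $o(R)$ of them contain a good $s$. So the square $|\re x|,|\im x|\le R$ contains at least $2\theta R-12R/L-o(R)$ zeros that are $\eps$-close to $\F(\xi_1,\xi_2)$. Since $\Delta W_0/2\pi$ is $\theta$ times length on $\R$, the square contains $2\theta R+o(R)$ zeros in all. Letting $L\to\infty$ completes the proof.
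\end{proof}

\section{Repeated differentiation}

\subsection{Problem set-up}

Put $U_{n,k}=\frac1n\log|n^{-k}P_n^{(k)}|$. From now on we add the constant $\int_0^t\log(1-s)\,ds$ to $U_t$. Then $U_{n,k_n}\to U_t$ in $\Lloc$ whenever $k_n/n\to t\in\T$. Write $\m=dt\otimes\mu_t$. This is the weak limit of the measures that put mass $n^{-2}$ at each pair $(k/n,w)$ with $P_n^{(k)}(w)=0$.

\begin{lemma}\label{flow.lem}
Every sequence $P_n$ has a subsequence with a limiting flow.
\end{lemma}

\begin{proof}
Let $D$ be a disk containing all roots well inside it. The difference $U_{n,k+1}-U_{n,k}$ is $1/n$ times the logarithm of the modulus of the Cauchy transform of $\mu_{n,k}$. So its positive part has norm $O(1/n)$ in $L^1(D)$. The integrals $\int_DU_{n,k}\,dA$ are bounded, and hence $\sum_k\|U_{n,k+1}-U_{n,k}\|_{L^1(D)}=O(1)$.

Choose a subsequence along which $\mu_{n,\lfloor nt\rfloor}$ converges for rational $t$, and along which the partial sums over $k<nt$ converge for all $t$ (Helly's theorem). Let $\T$ be the set of continuity points of the monotone limit.
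\end{proof}

\begin{lemma}\label{points.lem}
The measure $\mu_t^{\rm ac}$ is carried by smooth points, and $\mu_t^{\rm curve}$ is carried by jump points.
\end{lemma}

\begin{proof}
The Cauchy transform $G$ of a finite measure is differentiable in the $L^1$ sense at Lebesgue-almost every point \cite{ABC14}. The absolutely continuous part of the measure gives no mass to $\{G=0\}$ \cite{APR20}. At a point $z$ of differentiability, the Poincar\'e inequality on dyadic disks shows that the mean of $|U_t(z+x)-U_t(z)-\re(G(z)x)|$ over $|x|\le r$ is $O(r^2)$. The sub-mean value property then gives \eqref{smooth} for small $x$. Logarithmic growth gives it for the remaining $x$.

Now consider a rectifiable curve. At almost every point $z$ of it, $r^{-1}\mu_t(z+r\,\cdot)$ converges to $\theta$ times length on the tangent line, where $\theta$ is the density of $\mu_t$ on the curve. Also, the principal value $b=\lim_{r\to0}\int_{|w-z|>r}(z-w)^{-1}d\mu_t(w)$ exists \cite{MM94}. Write
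\[
\frac{U_t(z+rx)-U_t(z)}r=\frac1r\int\log\Bigl|1+\frac{rx}{z-w}\Bigr|\,d\mu_t(w),
\]
and split the integral at $|w-z|=Kr$. The outer part is $\re(bx)+O(|x|^2/K)+o(1)$. If $e$ is a unit tangent vector, the inner part tends in $\Lloc$ to $\theta\int_{-K}^K\log|1-x/(se)|\,ds$. This tends to $\pi\theta|\im(x/e)|$ as $K\to\infty$. So \eqref{jump} holds with $G^\pm=b\mp i\pi\theta/e$ whenever $\theta>0$.
\end{proof}

\subsection{Smooth points}

The one-sided bound \eqref{smooth}, at a single point, is enough to control all the derivatives along the line $s\mapsto z-s/\xi$.

\begin{proposition}\label{tube.prop}
Let $t\in\T$, let $z$ be a smooth point of $\mu_t$ with $G_t(z)=\xi$, and let $\eps,\delta>0$. There is $L$ such that the following holds for all small $r$ and then all large $n$. Let
\[
\mathcal C=\{(t+s,\ z-s/\xi+y):\ 0\le s\le Lr,\ |y|\le r/(2|\xi|)\}.
\]
Then at most $\delta n^2\operatorname{vol}(\mathcal C)$ of the roots $w$ of the $P_n^{(k)}$ with $(k/n,w)\in\mathcal C$ fail to be $\eps$-close to $\F(\xi)$.
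\end{proposition}

\begin{proof}
Let $k_0=\lfloor nt\rfloor$, and define
\[
f(x)=n^{-k_0}e^{-nU_t(z)}P_n^{(k_0)}\Bigl(z+\frac{x}{n\xi}\Bigr),\qquad q_l=e^{-x}f^{(l)}.
\]
By \eqref{smooth}, there is $K\ge1$ such that $\log|q_0(x)|\le K|x|^2/n+o(n)$ for $|x|\le2n$. The mean of $U_t$ over any disk centered at $z$ is at least $U_t(z)$. So there are points $x_*=o(n)$ with $\log|q_0(x_*)|\ge-o(n)$.

Put $m=n/(1000K)$ and let $1\le l\le m$. Cauchy's formula reads
\[
q_l(x)=\frac{l!}{2\pi i}\oint_{|y|=l}q_0(x+y)\,e^y\,\frac{dy}{y^{l+1}}.
\]
On this circle $\re y=l-|y-l|^2/2l$. Also $|x+y|^2\le2|x+l|^2+2|y-l|^2$ and $l!\,e^l/l^l\le3\sqrt l$. Therefore
\begin{equation}\label{upper}
\log|q_l(x)|\le2K|x+l|^2/n+o(n),\qquad|x|\le n.
\end{equation}

For a lower bound, apply \eqref{taylor} at $x_*$:
\[
|q_0(x_*)|\le\int_0^{5m}|q_l(x_*-s)|\frac{s^{l-1}e^{-s}}{(l-1)!}\,ds+e^{-m}\max_{D(x_*,6m)}|q_0|.
\]
The last term is at most $e^{-m/2}$. On $[0,5m]$, the probability density $s^{l-1}e^{-s}/(l-1)!$ is at most $\exp(-(s-l+1)^2/10m)$. Let $R=nr$. By \eqref{upper}, the range $|s-l|\ge R/2$ contributes an amount that is exponentially small in $n$. Hence $\max_{D(-l,R)}\log|q_l|\ge-o(n)$, uniformly in $l\le m$.

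Thus, for small $r$ and large $n$, condition \eqref{doubling} holds with $N=3000Knr^2$ and $T=\lceil Lnr\rceil+1$. We have $N/R=3000Kr$ and $R/T\le1/L$. Moreover $NT$ is at most a constant, depending only on $K$ and $\xi$, times $n^2\operatorname{vol}(\mathcal C)$. The proposition follows from Theorem \ref{one.thm}.
\end{proof}

\subsection{The motion of the curves}

To apply Theorem \ref{two.thm}, we must show that a typical curve is present both shortly before and shortly after time $t$.

The set of jump points $(t,z)$ with $t\in\T$ is Borel. By the theorems of Lusin and Egorov it is, up to an $\m$-null set, a countable union of compact sets $J$ on which:
\begin{itemize}
\item the values $G^\pm$, suitably labeled as $\xi_1,\xi_2$, are continuous;
\item the convergence \eqref{jump} is uniform;
\item $\mu_t(D(z,r))\le Cr$ and $U_t(z+x)\le U_t(z)+C|x|$, for all $r$ and $x$.
\end{itemize}
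Fix such a set $J$.

\begin{lemma}\label{pair.lem}
Let $p_j=(t_j,z_j)$ and $p_j'=(t_j',z_j')$ be points of $J$ tending to $p\in J$. Suppose $r_j\to0$ and $(p_j'-p_j)/r_j\to(s,y)$. Write $\xi_i=\xi_i(p)$. Then, for each $i$ with $\xi_i\ne0$,
\[
d_j:=\frac{U_{t_j'}(z_j')-U_{t_j}(z_j)}{r_j}\longrightarrow\re(\xi_iy)+s\log|\xi_i|.
\]
If $\xi_1\xi_2=0$, then $s=0$.
\end{lemma}

\begin{proof}
By symmetry and passage to a subsequence, we may assume that $t_j'\ge t_j$ and $d_j\to d\in[-\infty,\infty]$. For large $n=n_j$, put $R=nr_j$, $k=\lfloor nt_j\rfloor$, $l=\lfloor nt_j'\rfloor-k$, and
\[
f(x)=n^{-k}e^{-nU_{t_j}(z_j)}P_n^{(k)}(z_j+x/n).
\]
Let $W(x)=\max_i\re(\xi_ix)$. If $n_j$ grows fast enough, then $R\to\infty$, $l/R\to s$, and in $\Lloc$
\[
R^{-1}\log|f(Rx)|\to W(x),\qquad R^{-1}\log|f^{(l)}(Rx)|-d_j\to W(x-y).
\]

Fix $i$. There are arbitrarily large disks on which both $W(x)$ and $W(x-y)$ are given by the $i$-th term. We apply Lemma \ref{cauchy.lem} with $\zeta=\xi_i$ at the points $Rx$, for $x$ within distance $1$ of the center of such a disk.

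If $\xi_i\ne0$, then \eqref{forward} gives $d-\re(\xi_iy)\le s\log(|\xi_i|+s/\rho)$ for every $\rho$. Inequality \eqref{backward}, with $m=(s+1)R$, gives $d-\re(\xi_iy)\ge s\log|\xi_i|$. This proves the first claim. It also shows that $d$ is finite, since $\xi_1\neq\xi_2$.

If $\xi_i=0$ and $s>0$, then \eqref{forward} gives $d\le s\log(s/\rho)$ for every $\rho$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{curves.thm}]
\emph{Step 1: The values $G^\pm$ are nonzero.} Let $J_0$ be the compact subset of $J$ where $\xi_1\xi_2=0$. By Lemma \ref{pair.lem} and compactness, for each $\eta>0$ any two sufficiently close points of $J_0$ satisfy $|t-t'|\le\eta|z-z'|$. Divide $J_0$ into finitely many pieces on which this holds with $\eta=1$.

Consider the points of one piece with $z$ in a square of side $h$. They are within $2h$ of each other. So for small $h$ their times lie in an interval of length $2\eta h$, and they have $\m$-measure at most $C\eta h^2$. Summing over $O(h^{-2})$ squares and letting $\eta\to0$ gives $\m(J_0)=0$.

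\emph{Step 2: The curves persist.} At points of $J\setminus J_0$, subtracting the two limits in Lemma \ref{pair.lem} gives \eqref{RH}. Fix such a point, and rotate so that $\xi_1-\xi_2$ is purely imaginary there. By \eqref{RH}, a neighborhood $J'$ of this point in $J$ is a Lipschitz graph over a set in the $(t,\re z)$-plane. Countably many such neighborhoods cover $J\setminus J_0$, which proves the last assertion of the theorem.

Since $\mu_t(D(z,r))\le Cr$ on $J$, the projection of $\m|_{J'}$ to that plane is absolutely continuous. So $\m$-almost every $p=(t,z)\in J'$ projects to a Lebesgue density point of the projection of $J'$.

Fix such a $p$, and let $r_j\to0$ be arbitrary. There are points $(t_j^\pm,z_j^\pm)\in J$, at distance $O(r_j)$ from $p$, with $(t_j^\pm-t)/r_j\to\pm1$. By Lemma \ref{pair.lem} and the uniformity of \eqref{jump},
\begin{equation}\label{persist}
\frac{U_{t_j^\pm}(z+r_jx)-U_t(z)}{r_j}\longrightarrow\max_i\bigl(\re(\xi_ix)\pm\log|\xi_i|\bigr)\quad\text{in }\Lloc.
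\end{equation}
The left side is at most $C(1+|x|)$.

\emph{Step 3: The roots.} Suppose the first assertion of the theorem fails at this $p$, for some $\eps$ and some $k_n$. Then there are $\delta>0$ and $r_j\to0$ such that, for each $j$ and infinitely many $n$, at least $\delta nr_j$ roots in $D(z,r_j)$ are not $\eps$-close to $\F_{t,z}$. Choose such an $n=n_j$, very large, and put $R=nr_j$. Let $f_{-1},f_0,f_1$ be the functions
\[
n^{-k}e^{-nU_t(z)}P_n^{(k)}(z+x/n),\qquad k=\lfloor nt_j^-\rfloor,\quad k_n,\quad\lfloor nt_j^+\rfloor.
\]

By \eqref{jump} and \eqref{persist}, these have the limits required in Theorem \ref{two.thm}. They also obey the required upper bound. On a fixed large disk this follows by bounding $U_{n,k}$ by its means over disks of radius $r_j$, which converge uniformly. Outside that disk it follows from $U_{n,k}(w)\le\log(|w|+C)$.

Theorem \ref{two.thm} now shows that only $o(nr_j)$ roots are exceptional, a contradiction. So the assertion holds at $\m$-almost every jump point, and Fubini's theorem completes the proof.
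\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main.thm}]
The first assertion follows from Lemma \ref{points.lem} and Theorem \ref{curves.thm}. For the count, replace the smooth and jump parts of $E$ by compact subsets that carry nearly all their mass. Decreasing $\eps$ only decreases the count. We may therefore take $2\eps$ smaller than the distance between these subsets, and treat them separately.

Suppose $E$ consists of smooth points, and let $\delta>0$. Each point of $E$ lies in arbitrarily small cylinders $\mathcal C$ as in Proposition \ref{tube.prop}, all of the same shape. By Vitali's covering theorem for Lebesgue measure, there are finitely many disjoint such cylinders, of diameter less than $\eps$, whose interiors cover $E$ up to a set of $(dt\otimes\mu_t^{\rm ac})$-measure $\delta$. Their total volume is bounded independently of $\delta$. They contain at least
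\[
n^2\Bigl(\int_0^1\mu_t^{\rm ac}(E_t)\,dt-\delta\Bigr)-o(n^2)
\]
pairs $(k/n,w)$, of which at most $C\delta n^2$ are exceptional. Let $\delta\to0$.

Suppose $E$ consists of jump points. Fix a time $t$ for which Theorem \ref{curves.thm} holds. Use the Besicovitch--Vitali theorem to cover $\mu_t$-almost all of $E_t$ by small disjoint disks in which the proportion of exceptional roots is at most $\delta$. As $\delta$ is arbitrary, at least $n\mu_t(E_t)-o(n)$ roots of $P_n^{(\lfloor nt\rfloor)}$ are counted. Integrating in $t$ with Fatou's lemma finishes the proof.
\end{proof}

\section{Examples}

We first show that the third exponential cannot be dropped. The equation $\xi^2=2^\xi$ has three real solutions, namely $2$, $4$ and $\xi_0\approx-0.767$.

\begin{proposition}
Let $P_n$ be the Taylor polynomial of degree $n$ of
\[
F_n(z)=e^{\xi_0nz}+e^{2nz}+e^{4nz}.
\]
Its roots lie in the unit disk. For $0<t<10^{-4}$ and $k/n\to t$, the roots of $P_n^{(k)}$ in $|z|<10^{-4}$ have a limiting distribution of positive density on a segment. Every local limit around these roots is a sum of three nonzero exponentials, and its zeros are not an arithmetic progression.
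\end{proposition}

\begin{proof}
The coefficients satisfy $0<a_{n-j}/a_n\le3\cdot4^{-j}$, which confines the roots to the unit disk. For $k\le n/2$ and $|z|\le10^{-4}$,
\[
n^{-k}|F_n^{(k)}(z)-P_n^{(k)}(z)|\le3\cdot4^k\sum_{j>n-k}\frac{(4n|z|)^j}{j!}=O(e^{-2n}).
\]
Since $|\xi|=2^{\xi/2}$ for all three frequencies, the terms of $n^{-k}F_n^{(k)}$ have moduli $\exp(\xi(n\re z+\frac k2\log2))$. The largest is at least $1$.

So the roots in question lie within $O(1/n)$ of the line $\re z=-\frac k{2n}\log2$. They have limiting density $(4-\xi_0)/2\pi$ there, and the three terms have comparable size near each of them. By Hadamard's theorem, a function of exponential type whose zeros are simple and form an arithmetic progression is a sum of two exponentials.
\end{proof}

\begin{remark}[Some derivatives must be excluded]
Let $n=4m$, and let $P_n$ be the polynomial divisible by $z^{2m}$ with $P_n^{(2m)}=(z^m-1)^2$. Its roots are bounded. At $t=1/2$ all the roots are double, so neither local picture applies.
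\end{remark}

\begin{remark}[Connection to the radial problem]
The radial limit in \cite{FY19,HP26,OR26,Jal26} is absolutely continuous for $t>0$ when the initial distribution has no atom at the origin. For any sequence with this limiting flow, Theorem \ref{main.thm} gives the pairing principle for all but $o(n^2)$ roots of the derivatives.

Other sequences with radial limits keep mass on a circle. Let $\alpha_-<\alpha_+$ be the masses of the open and closed disks that it bounds. Then $G^\pm=\alpha_\pm/z$, so there is no resonance. At almost every time, the roots on the circle therefore look locally like those of $z^m-c$ with $m=n(\alpha_+-\alpha_-)$. By \eqref{velocity}, they move with velocity
\[
v=-z\,\frac{\log\alpha_+-\log\alpha_-}{\alpha_+-\alpha_-}.
\]
In this sense the binomial $z^N-1$, used in \cite{HP26} to show that the universality conjecture needs a hypothesis, is the only local mechanism by which a circle can survive.
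\end{remark}

\begin{remark}[Connection to real roots]
On a line of symmetry of $\mu_t$ we have $|G^+|=|G^-|$, so there is no resonance. This covers the real axis for polynomials with real coefficients, and the rays for the polynomials $p(z^m)$ of \cite{HP26} with $m$ fixed.

If all roots are real, with limiting density $\rho$ and Hilbert transform $H\rho$, then $G^\pm=\pi(H\rho\mp i\rho)$. Formula \eqref{velocity} becomes $\rho v=-\frac1\pi\arctan(\rho/H\rho)$. Up to an additive constant on each of the sets $\{\pm H\rho>0\}$, this is the flux in Steinerberger's equation \cite{Ste19}.
\end{remark}

\end{document}
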